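\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{defin}{Definition}[section]
\newtheorem{teo}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{rmk}[defin]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\epsilon}

\title{Departure from the flat edge in first-passage percolation\\ and sticky Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Durrett and Liggett showed that the limit shape of planar first-passage percolation has a flat edge when the edges of minimal weight contain infinite oriented paths. We find how the shape leaves this flat edge when the remaining weights accumulate at the minimum. If their distribution function is regularly varying there with index $\beta$, the departure has exponent $2+1/\beta$, and we obtain its exact asymptotics. For weights with a positive density above the atom, it is cubic with an explicit coefficient. The proof goes through a scaling limit built from ordered sticky Brownian motions. In the cubic case, this limit is shared with the exactly solvable Bernoulli-exponential model.
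\end{abstract}

\noindent{\it AMS 2020 subject classification:} 60K35, 82B43, 60J60.\\
{\it Keywords.} First-passage percolation, limit shape, oriented percolation, sticky Brownian motion.

\section{Main result}\label{S:main}

\noindent{\bf First-passage percolation and its flat edge.}
We draw the square lattice as $\{(x,t)\in\Z^2: x+t\text{ even}\}$, with undirected edges between $(x,t)$ and $(x\pm1,t+1)$ and origin $o$. The edges carry i.i.d.\ weights $\tau_e\ge1$ with $\E[\tau_e^2]<\infty$. The passage time $T(z,z')$ is the least total weight of a path from $z$ to $z'$. The time constant $\mu$ is the norm on $\R^2$ given at lattice points by $\mu(z)=\lim_k T(o,kz)/k=\inf_k\E[T(o,kz)]/k$, and its unit ball is the limit shape \cite{ADH17}. We set $m(v):=\mu(v,1)$, which is an even convex function.

Call $\tau_e-1$ the {\em toll} of $e$, and call $e$ {\em open} if its toll is zero. We assume that $p:=\P(\tau_e=1)\in(p_c,1)$, where $p_c$ is the critical parameter of oriented percolation. Let $\alpha=\alpha(p)$ and $\sigma^2=\sigma^2(p)$ be the speed and the asymptotic variance of the right edge of oriented percolation, and let $\alpha':=\alpha'(p)>0$; see Section \ref{S:prelim}.

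By Durrett and Liggett \cite{DL81} and Marchand \cite{M02}, $m(v)=1$ exactly when $|v|\le\alpha$. This is the flat edge. Auffinger and Damron \cite{AD13} proved that it does not end in a corner, that is, $m(\alpha+\delta)=1+o(\delta)$ as $\delta\downarrow0$. Their result leaves open the true order of $m(\alpha+\delta)-1$; see \cite[Section 2.5]{ADH17} for what is known outside the flat edge. We determine this order, and the constant, for laws that accumulate at their minimum:
\begin{equation}\label{RV}
G(h):=\P(0<\tau_e-1\le h)\ \text{ is positive and regularly varying at $0$ with index }\beta\in(0,\infty).
\end{equation}
This assumption is in force throughout. The simplest example is an atom at $1$ together with a uniform law on $[1,2]$.

\medskip
\noindent{\bf Small tolls and sticky Brownian motions.}
A path that slightly outruns the speed $\alpha$ does so by using rare edges with very small tolls. Thus we are led to perturb supercritical oriented percolation by a few extra edges. Schertzer and Sun \cite{SS18} showed that right edges for two nearby percolation parameters converge to a sticky pair of Brownian motions. Here the extra edges have to be paid for, and there is one right edge for each budget. The following process describes their interaction.

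\begin{defin}[Sticky system]\label{D:sticky}
Let $J\ge0$, $\theta_0\ge0$ and $\theta_1,\dots,\theta_J>0$. For $x\in E_J:=\{x_0\le\dots\le x_J\}$, let
$b_j(x):=\sum_{i=0}^j\theta_i1_{\{x_{j-i}=x_j\}}$.
A continuous $E_J$-valued process $X=(X^0,\dots,X^J)$ is a sticky system with rates $\theta$ if the processes $X^j_t-\int_0^tb_j(X_s)ds$ are martingales and
\[
\langle X^j,X^k\rangle_t=\int_0^t1_{\{X^j_s=X^k_s\}}ds,\qquad 0\le j,k\le J.
\]
\end{defin}

One should think of $X^j$ as the right edge with budget $j$. It profits from an edge of price $i$ only while it coincides with $X^{j-i}$.

\begin{teo}\label{T:wellposed}
For every starting point in $E_J$, a sticky system with rates $\theta$ exists and is unique in law.
\end{teo}

A path is {\em upward} if its time coordinate increases at each step. Let $r(w,n)$ be the largest $x$ such that some upward path from $(-\infty,0]\times\{0\}$ to $(x,n)$ has total toll at most $w$. Choose any $\kappa_\eps>0$ with $G(\kappa_\eps)\sim\sigma\eps/\alpha'$ as $\eps\downarrow0$, and let
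\begin{equation}\label{Reps}
R^\eps_t(w):=\frac\eps\sigma\big(r(w\kappa_\eps,n)-\alpha n\big),\qquad n=\lceil t/\eps^2\rceil .
\end{equation}

\begin{teo}[Scaling limit]\label{T:limit}
As $\eps\downarrow0$, the finite-dimensional distributions and the means of $(R^\eps_t(w))_{t,w\ge0}$ converge to those of a field $(R_t(w))_{t,w\ge0}$ whose law depends only on $\beta$. This field is the limit in finite-dimensional distribution of $X^{\lfloor w/\Delta\rfloor}_t$ as $\Delta\downarrow0$, where $X$ is the sticky system started from $0$ with $\theta_0=0$ and $\theta_i=(i\Delta)^\beta-((i-1)\Delta)^\beta$.
\end{teo}

We can now state our main theorem. Let $q(u):=\inf\{h:G(h)\ge u\}$, so that $G(q(u))\sim u$ and $q(u)=u^{1/\beta+o(1)}$ as $u\downarrow0$.

\begin{teo}\label{T:main}
There is a constant $C_\beta\in(0,\infty)$, depending only on $\beta$, such that
\[
m(\alpha+\delta)-1\ \sim\ C_\beta\,\frac{\delta^2}{\sigma^2}\;q\Big(\frac\delta{\alpha'}\Big)\qquad\text{as }\delta\downarrow0 .
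\]
Moreover $C_1=4/27$. In particular, if $G(h)\sim ah$ as $h\downarrow0$, then
\[
m(\alpha+\delta)-1\ \sim\ \frac{4\,\delta^3}{27\,a\,\alpha'(p)\,\sigma^2(p)} .
\]
\end{teo}

\begin{rmk}
The exponent is $2+1/\beta$, so every value in $(2,\infty)$ occurs. Theorem 4 of the preprint \cite{Z07} asserts that the exponent is at most $2$ for all laws with $p>p_c$ and an exponential moment. Theorem \ref{T:main} shows that this cannot hold in that generality. In other regimes, parabolic arcs appear for the chemical distance in the limit $p\to1$ \cite{BEGG14}, and strict convexity has recently been announced for exponential weights \cite{O26}. Neither work covers the laws \eqref{RV}.
\end{rmk}

\medskip
\noindent{\bf A solvable case.}
The number $4/27$ comes from the Bernoulli-exponential model of Barraquand and Corwin \cite{BC17}; see also \cite{BR19}. In its symmetric version, only upward paths are allowed. Independently at each vertex, one of the two upward edges is chosen uniformly and is open, and the other has an exponential toll of mean $1$. Define $R^\eps$ for this model by \eqref{Reps} with $\alpha=0$, $\sigma=1$ and $\kappa_\eps=\eps$. Vet\H{o} \cite[Theorems 1.1 and 1.3]{V23} proved that $R^\eps_1(w)$ converges in law, along $\eps=(2n)^{-1/2}$, to a variable $H_w$ whose distribution function is an explicit Fredholm determinant. He also proved that
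\begin{equation}\label{veto}
2^{4/9}3^{-1/3}w^{1/9}\big(H_w-3\cdot2^{-2/3}w^{1/3}\big)
\end{equation}
converges to the GUE Tracy--Widom law as $w\to\infty$. We show that $H_w$ is universal.

\begin{teo}\label{T:BE}
Theorem \ref{T:limit} holds for the Bernoulli-exponential model, with $\beta=1$. Hence $R_1(w)$ has the law of $H_w$ when $\beta=1$. For first-passage percolation with $G(h)\sim ah$, all $y\in\R$ and all $w>0$,
\[
\lim_{n\to\infty}\P\Big(T\big((-\infty,0]\times\{0\},\,[\alpha n+y\sigma\sqrt n,\infty)\times\{n\}\big)>n+\frac{\sigma w}{a\alpha'\sqrt n}\Big)=\P(H_w<y).
\]
\end{teo}

The first assertion also provides the time-dependent limit whose existence was left open in \cite[Remark 1.5]{V23}. A related distance on coalescing walks, in which all tolls are equal, is studied in \cite{VV23}.

\medskip
\noindent{\bf Technical remarks.}
The idea we take from \cite{SS18} is that stickiness need not be computed from the microscopic dynamics: for ordered right edges, it can be read off from the change of speed $\alpha'(p)$. The obstacle in our setting is that $\alpha'(p)$ measures the effect of using extra edges without limit, whereas a budget limits their number. Proposition \ref{P:one} shows that a single extra edge already produces the full change of speed over short macroscopic times. Our proof of uniqueness in Theorem \ref{T:wellposed} follows the plan of Howitt and Warren \cite{HW09} for their exchangeable systems, namely induction on the number of particles and a study of the exit from the diagonal. We do not know $C_\beta$ explicitly for $\beta\ne1$.

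\section{Preliminaries}\label{S:prelim}

{\em Level} $t$ is the set of vertices with time coordinate $t$, and {\em row} $t$ is the set of edges between levels $t$ and $t+1$. We view upward paths as functions of time. The pointwise maximum and minimum of two upward paths are upward paths that use only edges of the two. An {\em open path} is an upward path of open edges, and a {\em percolation point} is the start of an infinite one. The letters $C,c$ denote positive constants that may change from line to line.

Let $\rho_{x,s}(t)$ be the rightmost point of level $t$ reached by an open path from $(-\infty,x]\times\{s\}$. Write $\rho=\rho_{0,0}$, and let $\gamma$ be the rightmost infinite open path from $(-\infty,0]\times\{0\}$. We will also {\em mark} some of the edges that are not open, independently, so that each edge is marked with probability $u$. Then $\rho^u$ is the right edge when marked edges may be used freely, and $\hat\rho^u$ is the right edge when at most one may be used. Thus $\gamma\le\rho\le\hat\rho^u\le\rho^u$. To {\em rescale} is to apply $(x,t)\mapsto(\eps(x-\alpha t)/\sigma,\eps^2t)$. We use the following facts.

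\begin{itemize}
\item[(F1)] \cite{D84} We have $\alpha(p)=\lim\E[\rho(t)]/t=\inf\E[\rho(t)]/t>0$ and $\alpha(p+u)-\alpha(p)\ge2u$. The probability that $o$ starts an open path of $k$ steps but no infinite one is at most $Ce^{-ck}$. So is the probability that $k$ given vertices of one level contain no percolation point.
\item[(F2)] \cite{K89} Given that $o$ is a percolation point, the times at which $\gamma=\rho$ cut $\gamma$ into i.i.d.\ pieces. Their durations have exponential tails, and the increments of $\gamma(t)-\alpha t$ over them are centered.
\item[(F3)] \cite[Propositions 2.2 and 3.3]{SS13} Two rescaled right edges with converging starting points converge to coalescing standard Brownian motions.
\item[(F4)] \cite[Corollary 2.2 and Proposition 3.5]{SS18} The function $\alpha$ is differentiable on $(p_c,1)$. If $u/\eps\to\sigma\theta/\alpha'$, then the rescaled $\rho^u$ converges to a standard Brownian motion with drift $\theta$.
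\end{itemize}

\begin{lem}\label{L:tails}
For each $K$ there are $C,c$ such that for all $n\ge1$, $y\ge0$ and $u\le K/\sqrt n$,
\[
\P\Big(\max_{s\le n}(\alpha s-\gamma(s))>y\sqrt n\Big)+\P\Big(\max_{s\le n}(\rho^u(s)-\alpha s)>y\sqrt n\Big)\le Ce^{-cy}.
\]
\end{lem}

\begin{proof}
Let $y\ge1$. Given that $o$ is a percolation point, the first bound follows from (F2): use the exponential Doob inequality with parameter $c/\sqrt n$ for the first $n$ pieces, and a union bound on their durations. Without conditioning, $\gamma(0)\ge-y/2$ except with probability $Ce^{-cy}$, and we take a union bound over these starting points.

By (F4) and monotonicity, there is $y_0$ such that the second probability is at most $1/e$ at $y=y_0$, for all $n$. Restart from a full half-line each time $\rho^u(s)-\alpha s$ passes a multiple of $y_0\sqrt n+1$. This gives the exponential decay.
\end{proof}

For large $n$, let $L=L_n$ be the least even integer above $(\log n)^4$. Let $\G_n$ be the event that, inside $[-n^2,n^2]^2$,
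\begin{itemize}
\item[(i)] a vertex from which there is an upward (or downward) path of $L$ open edges has an infinite such path;
\item[(ii)] every horizontal interval of length $L$ contains a vertex of a bi-infinite open path.
\end{itemize}
Then $\P(\G_n^c)=O(n^{-K})$ for every $K$. Indeed, by (F1), property (i) holds even with $\ell=\lceil\sqrt L\rceil$ in place of $L$, except with probability $Cn^4e^{-c\ell}$. An interval of length $L$ contains $c\ell$ vertices more than $2\ell$ apart. Each of them, independently and with probability bounded below, has paths of $\ell$ open edges in both directions. This gives (ii).

\begin{lem}[Restart]\label{L:restart}
Give the edges costs in $[0,\infty]$ that vanish on open edges. For $0\le s\le n$ and $|x|\le n$, let $A$ be the set of points of level $s$ reached from $(-\infty,x]\times\{0\}$ by upward paths of cost at most $w$.
\begin{enumerate}
\item[\rm(a)] $A$ contains every point $y\le\max A$ of level $s$ that is reached by an open path from level $0$.
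\item[\rm(b)] On $\G_n$, $A$ contains a percolation point in $[\max A-L,\max A]$. Hence any upward path from $(-\infty,\max A-L]\times\{s\}$ can be replaced by one that starts in $A$, costs no more, and ends weakly to its right.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), take the minimum of the open path to $y$ and a path to $\max A$. On $\G_n$ we have $\max A\in[x-s-L,x+s]$, so (ii) and (a) give the percolation point. For the last claim, take the maximum with an infinite open path from that point.
\end{proof}

All variables to which we apply this lemma have $L^2$ norm $O(n)$. Therefore $\G_n^c$ contributes $O(n^{-K})$ to their means, and we will not display such terms. For instance, restarting at time $t$ gives $\E[\rho^u(2t)]\ge2\E[\rho^u(t)]-CL_{2t}$. Iterating this and using (F1), we get, uniformly in $u$ and $t\ge2$,
\begin{equation}\label{mean}
\alpha(p+u)\,t\le\E[\rho^u(t)]\le\alpha(p+u)\,t+C(\log t)^4 .
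\end{equation}

\begin{lem}\label{L:coal}
For $x\in2\Z$ and $t\ge1$, we have $\P(\rho_{x,0}(t)\ne\rho(t))\le C|x|/\sqrt t$.
\end{lem}

\begin{proof}
We first show that this probability is at most $1/2$ if $0\le x\le2\zeta\sqrt t$, with $\zeta$ small and $t$ large. Explore the open cluster of $(-\infty,0]\times\{0\}$ by revealing the upward edges from its vertices. An open path from level $0$ that ends to the right of $\rho(t)$ avoids this cluster, and by Lemma \ref{L:restart}(a) it stays strictly to the right of $\rho$. It remains open if we resample the revealed edges, and the resampled configuration is independent of $\rho$. So the probability is at most that of two independent right edges, started $x$ apart, keeping their order until time $t$. By the invariance principle this is small.

By a union bound, it is enough to estimate $a_t:=\P(\rho_{2,0}(t)\ne\rho(t))$. By Lemma \ref{L:restart}(a), two right edges that meet stay together, so $a_t$ is nonincreasing. Their difference at time $t$ has mean $2$, so it exceeds $\zeta\sqrt t$ with probability at most $2/(\zeta\sqrt t)$. Otherwise, on $\G_{2t}$, both lie from time $t$ on between the right edges started at time $t$ from $\rho(t)-L_{2t}$ and $\rho(t)+\zeta\sqrt t$. The first paragraph now gives $a_{2t}\le a_t/2+C/\sqrt t$ for large $t$, so $\sqrt t\,a_t$ is bounded.
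\end{proof}

From now on, $L$ and $\G$ stand for $L_n$ and $\G_n$ with $n=\lceil\eps^{-3}\rceil$, unless we say otherwise.

\section{Invariance principle for finitely many budgets}\label{S:finite}

Fix $J$ and $\theta$ as in Definition \ref{D:sticky}. Independently, let each edge be open with probability $p$, have {\em type} $i\in\{0,\dots,J\}$ with probability $(\sigma/\alpha')\eps(\theta_i+o(1))$, and be blocked otherwise. Open edges cost $0$, edges of type $i$ cost $i$, and blocked edges cannot be used. Take even integers $x^\eps_0\le\dots\le x^\eps_J$ with $\eps x_j^\eps/\sigma\to x_j$. Let $r^j(t)$ be the rightmost point of level $t$ that is reached, for some $k\le j$, by an upward path from $(-\infty,x^\eps_k]\times\{0\}$ of cost at most $j-k$. Let $X^\eps$ be the rescaling of $(r^0,\dots,r^J)$.

\begin{teo}\label{T:finite}
As $\eps\downarrow0$, $X^\eps$ converges in law to the sticky system with rates $\theta$ started from $x$. The means at fixed times converge as well.
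\end{teo}

\subsection{Outline of the proof}

The first step compares one extra edge with arbitrarily many.

\begin{prop}[One marked edge]\label{P:one}
Suppose that $u/\eps$ has a positive limit, and let $n=\lceil\eta/\eps^2\rceil$ with $\eta>0$ fixed. Then, with $C$ depending only on $p$,
\[
\E[\hat\rho^u(n)-\rho(n)]\ge\alpha'un\,\big(1-Cu\sqrt n-o(1)\big)\qquad\text{as }\eps\downarrow0 .
\]
\end{prop}

It allows us to identify the drifts of any limit point.

\begin{prop}\label{P:points}
The family $X^\eps$ is tight as $\eps\downarrow0$, its values at fixed times are uniformly integrable, and every limit point is a sticky system with rates $\theta$.
\end{prop}

\begin{prop}\label{P:unique}
Two sticky systems with the same rates and the same starting point have the same law.
\end{prop}

The last two propositions imply Theorems \ref{T:wellposed} and \ref{T:finite}. We prove the three in turn.

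\subsection{Proof of Proposition \ref{P:one}}

\noindent{\bf Step 1: $\rho$ and $\rho^u$ are usually equal.} Let $\pi(t):=\P(\rho^u(t)\ne\rho(t))$. We claim that for small $\eps$ and $t\le2n$,
\begin{equation}\label{pi}
\pi(t)\le Cu\sqrt t+u^{1/10}.
\end{equation}
On $\G$, both right edges are attained by paths starting in $[-L,0]$. So for $t\le u^{-1/4}$, counting the edges such paths can use gives $\pi(t)\le Cu^{1/2}$. For larger $t$, let $s=\lfloor t/2\rfloor$. On $\G$,
\[
\rho_{\rho(s)-L,\,s}(t)\le\rho(t)\le\rho^u(t)\le\rho^u_{\rho^u(s),\,s}(t).
\]
Compare both outer terms with $\rho_{\rho^u(s),s}(t)$, conditionally on the rows below level $s$. By Lemma \ref{L:coal}, \eqref{mean} and (F4),
\[
\pi(t)\le\pi(t-s)+\frac{C}{\sqrt t}\,\E[\rho^u(s)-\rho(s)+L]\le\pi(\lceil t/2\rceil)+Cu\sqrt t+\frac{CL}{\sqrt t}.
\]
Iterating down to the scale $u^{-1/4}$ gives \eqref{pi}.

\medskip
\noindent{\bf Step 2: an intermediate scale.} Let $t_1=\lceil u^{-3/2}\rceil$ and fix $t\in[t_1,2t_1]$. Let $A_s$ and $A_s^u$ be the subsets of level $s$ reached from $(-\infty,0]\times\{0\}$ without and with marked edges. Put $I_s=[\rho^u(s)-L,\rho^u(s)]$, and let $B_s$ be the event $A^u_s\cap I_s\not\subset A_s$. We claim that
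\begin{equation}\label{Bs}
\P(B_s)\le\pi(s)+CuL^2\le Cu^{1/10},\qquad s\le t.
\end{equation}
Suppose that $\G$ holds and $\rho^u(s)=\rho(s)$, and take a path to a point $y\in A^u_s\cap I_s$. If its last $L\wedge s$ edges are open, then (i) and Lemma \ref{L:restart}(a) show that $y\in A_s$. Those edges lie within horizontal distance $CL$ of $\rho^u((s-L)^+)$. The box containing them is thus located by the rows below it, and it contains a marked edge with probability at most $CuL^2$. This proves \eqref{Bs}.

Let $y_s$ be the rightmost point reached at level $t$ when marked edges are allowed only below level $s$. Then $y_s$ increases from $y_0=\rho(t)$ to $y_t=\rho^u(t)$. On $\G$, the set $A^u_s\cap I_s$ contains a percolation point. Taking maxima with an infinite open path from that point shows two things. First, if $y_{s+1}>y_s$, then the path attaining $y_{s+1}$ leaves $A^u_s\cap I_s$ by a marked edge. Second,
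\[
y_{s+1}-y_s\le D_s:=\rho_{\rho^u(s)+1,\,s+1}(t)-\rho_{\rho^u(s)-L-1,\,s+1}(t).
\]
If $y_{s+1}>y_s$ and $B_s$ fails, the marked edge starts in $A_s$, and so $y_{s+1}\le\hat\rho^u(t)$. Let $M_s$ be the event that a marked edge of row $s$ starts in $I_s$. We conclude that on $\G$,
\[
\rho^u(t)-\hat\rho^u(t)\le\sum_{s<t}1_{B_s}1_{M_s}D_s .
\]
Given the rows below level $s$, which determine $B_s$, the event $M_s$ has probability at most $CuL$. Given also row $s$, the mean of $D_s$ is $L+2$. So the right side has mean at most $Ctu^{11/10}L^2=o(ut)$. Write $F(t):=\E[\hat\rho^u(t)-\rho(t)]$. Since $L=o(ut_1)$, \eqref{mean} and (F4) yield
\begin{equation}\label{base}
F(t)\ge\alpha'ut\,(1-o(1))\qquad\text{uniformly in }t\in[t_1,2t_1].
\end{equation}

\medskip
\noindent{\bf Step 3: doubling.} Restart $\hat\rho^u$ at time $s$ from $\hat\rho^u(s)-L$. On the event $\rho^u(s)=\rho(s)$, one marked edge is still available. Since $\E[\rho(\cdot)]$ is subadditive, we get
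\[
F(s+s')\ge F(s)+(1-\pi(s))F(s')-CL .
\]
Let $f_k$ be the minimum of $F(t)/t$, and $\pi_k$ the maximum of $\pi(t)$, over $t\in[2^kt_1,2^{k+1}t_1]$. Splitting $t$ into halves gives $f_{k+1}\ge(1-\pi_k)f_k-CL/(2^kt_1)$. By \eqref{pi}, the sum of the $\pi_k$ with $2^kt_1\le n$ is at most $Cu\sqrt n+o(1)$. Also $L/t_1=o(u)$. The proposition now follows from \eqref{base}. \qed

\subsection{Proof of Proposition \ref{P:points}}

Write $\rho^{[i]}$ and $\hat\rho^{[i]}$ for $\rho^u$ and $\hat\rho^u$ when the marked edges are those of type at most $i$. Let $\Theta_i=\theta_0+\dots+\theta_i$. On $\G$, for $s\le t$ and $0\le i\le j$,
\begin{equation}\label{sandwich}
\hat\rho^{[i]}_{r^{j-i}(s)-L,\,s}(t)\ \le\ r^j(t)\ \le\ \max\Big\{\rho^{[i]}_{r^j(s),\,s}(t),\ \rho^{[J]}_{r^{j-i-1}(s),\,s}(t)\Big\},
\end{equation}
where the last entry is omitted if $i=j$. The lower bound is Lemma \ref{L:restart}(b). For the upper bound, a path that uses an edge of type larger than $i$ after time $s$ has spent at most $j-i-1$ before. In particular,
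\begin{equation}\label{sandwich2}
\rho_{r^j(s)-L,\,s}(t)\le r^j(t)\le\rho^{[J]}_{r^j(s),\,s}(t).
\end{equation}
The increments of all the bounding processes are independent of the rows below level $s$. By \eqref{sandwich2} and Lemma \ref{L:tails}, $X^\eps$ oscillates by more than $\zeta$ on a given interval of length $\eta\le1$ with probability at most $Ce^{-c\zeta/\sqrt\eta}+o(1)$. This gives tightness and continuity of the limit points. The same bounds give uniform integrability of all powers of $X^\eps_t$.

Let $X$ be a limit point, with natural filtration $(\F_t)$, and put $\Delta^j=X^j_{t+\eta}-X^j_t$. We take conditional means in \eqref{sandwich} and let $\eps\downarrow0$. Proposition \ref{P:one}, (F4) and Lemma \ref{L:tails} give
\[
X^{j-i}_t-X^j_t+\Theta_i\eta(1-C\sqrt\eta)\ \le\ \E[\Delta^j\mid\F_t]\ \le\ \Theta_i\eta+C\sqrt\eta\,e^{-c(X^j_t-X^{j-i-1}_t)/\sqrt\eta},
\]
again without the last term if $i=j$. The passage to the limit is justified because both bounds are continuous functions of $X_t$. Similarly, \eqref{sandwich2} gives $0\le\E[\Delta^j\mid\F_t]\le\Theta_J\eta$. Choose the largest $i$ with $X_t^{j-i}=X^j_t$, for which $\Theta_i=b_j(X_t)$. We find that
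\begin{equation}\label{first}
\eta^{-1}\E[\Delta^j\mid\F_t]\to b_j(X_t)\qquad\text{boundedly as }\eta\downarrow0 .
\end{equation}

Next consider the rescaled difference between the two bounds in \eqref{sandwich2} after a time $\eta$. It is nonnegative, and as $\eps\downarrow0$ its conditional mean is at most $\Theta_J\eta+o(1)$ and its fourth moment is at most $C\eta^2$. By H\"older's inequality, its second moment is at most $C\eta^{4/3}$ in the limit. So we may replace $r^j$ and $r^k$ by their lower bounds in \eqref{sandwich2}, with an error $O(\eta^{7/6})$ in the conditional mean of $\Delta^j\Delta^k$. By (F3),
\[
\E[\Delta^j\Delta^k\mid\F_t]=\varphi_\eta(X^j_t-X^k_t)+O(\eta^{7/6}),
\]
where $\varphi_\eta(d)$ is the covariance at time $\eta$ of coalescing Brownian motions started $d$ apart. Therefore
\begin{equation}\label{second}
\eta^{-1}\E[\Delta^j\Delta^k\mid\F_t]\to1_{\{X^j_t=X^k_t\}}\qquad\text{boundedly as }\eta\downarrow0 .
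\end{equation}
Integrating \eqref{first} and \eqref{second} over $t$ shows that
\[
X^j_t-\int_0^tb_j(X_s)ds\quad\text{and}\quad X^j_tX^k_t-\int_0^t\big(X^j_sb_k(X_s)+X^k_sb_j(X_s)+1_{\{X^j_s=X^k_s\}}\big)ds
\]
are martingales. Thus $X$ is a sticky system. \qed

\subsection{Proof of Proposition \ref{P:unique}}

We use induction on $J$; existence is already known from Proposition \ref{P:points}. In every sticky system, $X^0$ is a Brownian motion with drift $\theta_0$, which settles the case $J=0$. For $J\ge1$, define
\[
Y^i=X^i-X^{i-1},\qquad Y=(Y^1,\dots,Y^J),\qquad Z=X^J-X^0,\qquad\Theta=\theta_1+\dots+\theta_J .
\]
On $\{Z=0\}$, the drift of $Y^i$ is $\theta_i$. The drift of $Z$ always lies in $[0,\Theta]$, and $d\langle Z\rangle=2\cdot1_{\{Z>0\}}dt$. Likewise $d\langle Y^i\rangle=2\cdot1_{\{Y^i>0\}}dt$. We use the standard fact that the future of a solution, conditioned on the past at a stopping time, is again a solution.

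\medskip
\noindent{\bf Step 1: away from the diagonal.} If $Z_0>0$, split the coordinates into two blocks at the widest gap. Until this gap closes, the blocks solve smaller problems of the same kind and have zero cross-variation. By induction and \cite[Theorems 4.10.1 and 4.6.1]{EK86}, their joint law up to that time is determined. Now repeat. By continuity, these times can accumulate only where $Z=0$. Hence the law of $X$ is unique up to the first zero $S$ of $Z$.

\medskip
\noindent{\bf Step 2: leaving the diagonal.} Fix a small $\eta$. Let $T$ be the first ring of an auxiliary clock that rings at rate $\eta^{-2}1_{\{Z_t>0\}}$. All bounds below are uniform over solutions. The mean time spent in $\{Z>0\}$ before $T$ is at most $\eta^2$. It\^o's formula for $\eta(1-e^{-Z/\eta})$ then shows, for any starting point, that
\[
A:=\E\int_0^T1_{\{Z_t=0\}}dt\le2\eta/\Theta .
\]
So $\E[T]\le C\eta$. Since this also bounds the mean remaining time at any moment, $\E[T^2]\le C\eta^2$. For bounded or nonnegative $g$ with $g(0)=0$,
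\begin{equation}\label{clock}
\E\int_0^Tg(Y_t)dt=\eta^2\,\E[g(Y_T)].
\end{equation}

Now start from $0$. Then $\E[Z_T]\le\Theta\E[T]\le C\eta$, so $\E\int_0^TZ_tdt\le C\eta^3$. It\^o's formula for $Z^2$ gives $\E[Z_T^2]\le C\eta^2$. For $i<k$,
\[
d\langle Y^i,Y^k\rangle=-1_{\{X^{i-1}<X^i=X^{k-1}<X^k\}}dt .
\]
Apply It\^o's formula to the nonnegative process $Y^iY^k$, whose other drift terms are at most $CZ$, and sum over $i<k$. It follows that the mean time before $T$ with two or more positive gaps is at most $C\eta^3$. By \eqref{clock}, exactly one gap is positive at time $T$, except with probability $O(\eta)$.

Let $g$ be continuous on $[0,\infty)$ with $g(0)=0$ and $|g|\le1$. Let $f$ be the bounded solution of $f-\eta^2f''=g$ with $f(0)=0$. Then $|f'|\le C/\eta$, $f''(0)=0$ and $f'(0)=\eta^{-2}\int_0^\infty g(y)e^{-y/\eta}dy$. It\^o's formula for $f(Y^i)$ and \eqref{clock} give
\[
\E[g(Y^i_T)]=\theta_iA\,\eta^{-2}\int_0^\infty g(y)e^{-y/\eta}dy+O(\eta).
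\]
This determines the law of $Y^i_T$ on $(0,\infty)$ up to $O(\eta)$ in total variation. The masses of these $J$ laws add up to $1+O(\eta)$, so $A=\eta/\Theta+O(\eta^2)$. We conclude that the law of $Y_T$ is within $O(\eta)$, in total variation, of the following law $\mu_\eta$: with probability $\theta_i/\Theta$, the $i$-th gap is exponential with mean $\eta$ and the other gaps vanish.

\medskip
\noindent{\bf Step 3: the resolvent.} Fix $\lambda>0$, $\xi\in\R$ and a bounded continuous function $\phi$. Let $e_t=\exp(-\lambda t+\mathrm i\xi X^0_t)$ and $\nu=-\lambda+\mathrm i\xi\theta_0-\xi^2/2$. Let $\mathcal V$ be the bounded set of values of $V=\E\int_0^\infty e_t\phi(Y_t)dt$ over all solutions started from $0$. For $z\in\mathbb C$, we have
\[
V-z=\E\int_0^\infty e_t(\phi(Y_t)+\nu z)dt .
\]
For a solution started with $X_0^0=0$ and $Y_0=y\ne0$, Step 1 determines
\[
k_z(y):=\E\int_0^Se_t(\phi(Y_t)+\nu z)dt=k_0(y)+z\,(\E[e_S]-1).
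\]
Comparing $Z$ with a Brownian motion with drift $\Theta$ gives $|k_z(y)|\le C(1+|z|)|y|$.

Split the integral for $V-z$ at $T$ and at the next zero of $Z$. The last part has modulus at most $\E[e^{-\lambda T}]\sup_{V'\in\mathcal V}|V'-z|$. By Step 2, $\E[\sup_{t\le T}|e_t-1|^2]\le C\eta$. Together with the second moment bounds on $T$ and $Z_T$ and the Cauchy--Schwarz inequality, this shows that the first two parts add up to
\[
\frac\eta\Theta(\phi(0)+\nu z)+\int k_z\,d\mu_\eta+O\big(\eta^{3/2}(1+|z|)\big).
\]
The main term does not depend on the solution. It is affine in $z$, its constant term is $O(\eta)$, and its slope has real part at most $-\lambda\eta/\Theta$. So it vanishes at some $z_\eta=O(1)$. Since $\E[e^{-\lambda T}]\le1-c\eta$, we obtain $\sup_{V\in\mathcal V}|V-z_\eta|\le C\sqrt\eta$. Letting $\eta\downarrow0$ shows that $\mathcal V$ is a single point.

With Step 1 and translation invariance, this determines the law of $X_t$ for every $t$ and every starting point. Uniqueness in law follows by \cite[Theorem 4.4.2]{EK86}. \qed

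\section{Convergence to the limit field}\label{S:field}

\begin{proof}[Proof of Theorem \ref{T:limit}]
Fix $W,\Delta>0$ and $J=\lfloor W/\Delta\rfloor$, and let $\theta_i=(i\Delta)^\beta-((i-1)\Delta)^\beta$. By \eqref{RV}, a toll lies in $((i-1)\Delta\kappa_\eps,i\Delta\kappa_\eps]$ with probability $P_i\sim\sigma\eps\theta_i/\alpha'$. Give such an edge type $i$ in a {\em lower} model and type $i-1$ in an {\em upper} model, blocking types above $J$. Both models are of the form studied in Section \ref{S:finite}, and we start them from $0$. For $w\le W$ and $j=\lfloor w/\Delta\rfloor$,
\[
X^{\eps,j}_{t,\rm lower}\le R^\eps_t(w)\le X^{\eps,j}_{t,\rm upper}.
\]

To compare the two, consider a third model. Its types $i\ge1$ have probabilities $P_i$, as in the lower model, and its type $0$ has probability $P_1+\sum_{i=1}^J(P_{i+1}-P_i)^+$. It can be coupled with the upper model so that no edge costs more in it. Since $(\theta_i)$ is monotone, its rate of type $0$ is $\vartheta_\Delta=\max\{\theta_1,\theta_{J+1}\}$, which tends to $0$ with $\Delta$.

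By Definition \ref{D:sticky}, raising $\theta_0$ from $0$ to $\vartheta_\Delta$ merely adds $\vartheta_\Delta t$ to every coordinate of a sticky system. Theorem \ref{T:finite}, applied to the lower and third models, therefore gives
\[
\limsup_{\eps\downarrow0}\E\big|R^\eps_t(w)-X^{\eps,j}_{t,\rm lower}\big|\le\vartheta_\Delta t .
\]
Since the lower model converges for each $\Delta$, all assertions follow on letting $\Delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:BE}]
The proofs of Proposition \ref{P:points} and Theorem \ref{T:limit} use only the following: the rows are i.i.d.\ and translation invariant, and Lemmas \ref{L:tails} and \ref{L:restart}(b), facts (F3) and (F4), and Proposition \ref{P:one} hold. We check these for the Bernoulli-exponential model, with $\alpha=0$ and $\sigma=\alpha'=1$. Here $u$ is the probability that the tolled edge at a vertex is marked.

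Every vertex is a percolation point, so Lemma \ref{L:restart}(b) holds with $L=0$, and starting from a half-line is the same as starting from its endpoint. The right edges $\rho_{x,s}$ are coalescing simple random walks, and $\rho^u$ is a nearest-neighbor walk with mean step $u$. This gives Lemma \ref{L:tails}, (F3) and (F4). Finally, $\hat\rho^u-\rho$ jumps from $0$ to $2$ with probability $u/2$, and away from $0$ it is a lazy symmetric walk. Hence $\P(\hat\rho^u(s)\ne\rho(s))\le Cu\sqrt s$, and
\[
\E[\hat\rho^u(n)-\rho(n)]=u\sum_{s<n}\P(\hat\rho^u(s)=\rho(s))\ge un(1-Cu\sqrt n).
\]
So Theorem \ref{T:limit} holds for this model, and $R_1(w)$ has the law of $H_w$.

For the last assertion, a path from level $0$ to level $n$ with weight less than $n+2$ must be upward. For large $n$, the event in question is thus $\{R^\eps_1(w)<y\}$, with $\eps=n^{-1/2}$ and $\kappa_\eps=\sigma\eps/(a\alpha')$. The Fredholm determinant that gives $\P(H_w<y)$ is continuous in $y$, so the probabilities converge.
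\end{proof}

To pass from the scaling limit to the time constant, we need a bound that is uniform in the time and in the budget.

\begin{lem}\label{L:exp}
There are $c_1,C>0$ such that for every $h>0$, all $\eps$ small enough depending on $h$, and all $t,w\ge0$,
\[
\E\big[\exp(c_1h^\beta R^\eps_t(w))\big]\le\exp\big(C(1+h^{2\beta}t+w/h)\big).
\]
\end{lem}

\begin{proof}
Call an edge {\em cheap} if its toll is at most $h\kappa_\eps$, and {\em dear} otherwise. Let $u=G(h\kappa_\eps)\sim\sigma\eps h^\beta/\alpha'$ and $n=\lceil u^{-2}\rceil$. For $b\in\R$, let $W(b)$ be the maximum of $x-\alpha t$ over the endpoints $(x,t)$, $t\le n$, of cheap upward paths that start at some $(x_0,s)$ with $s\ge0$ and $x_0\le b+\alpha s$.

Let $y\ge1$. Except with probability $Ce^{-cy}$, the rightmost infinite open path from $(-\infty,b+y/u]\times\{0\}$ stays to the right of all these starting points. In that case, the cheap paths stay weakly to the left of $\rho^u_{b+y/u,0}$. By Lemma \ref{L:tails}, there are therefore $c_0,C_0>0$, independent of $b$ and $h$, with
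\[
\E\big[e^{c_0u(W(b+1)-b)}\big]\le e^{C_0}.
\]

Let $M_k$ be the maximum of $x-\alpha t$ over the endpoints, with $t\le n$, of upward paths from $(-\infty,0]\times\{0\}$ with at most $k$ dear edges. Then $M_0\le W(1)$ and $M_k\le W(M_{k-1}+1)$. The event $\{M_{k-1}=b\}$ depends only on edges whose lower endpoint satisfies $x\le b+\alpha t$. These edges do not affect $W(b+1)$, because their upper endpoints are among its starting points. Hence $\E[e^{c_0uM_k}]\le e^{C_0(k+1)}$.

Now cut the time $N=\lceil t/\eps^2\rceil$ into blocks of length at most $n$, and prescribe the number $k_i$ of dear edges in each block. Restarting each block from a full half-line bounds the endpoint by a sum of independent variables. A path of toll at most $w\kappa_\eps$ has $\sum k_i\le w/h$. Summing over $(k_i)$ gives
\[
\E\big[e^{c_0u(r(w\kappa_\eps,N)-\alpha N)}\big]\le e^{(C_0+1)w/h}\Big(\sum_{k\ge0}e^{C_0(k+1)-(C_0+1)k}\Big)^{\lceil N/n\rceil}.
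\]
The lemma follows by rescaling and Jensen's inequality.
\end{proof}

\begin{prop}\label{P:lln}
There is $C_\beta\in(0,\infty)$ such that, for every $w>0$,
\[
\frac{R_A(wA)}A\ \longrightarrow\ \psi(w):=\Big(\frac w{C_\beta}\Big)^{\chi}\quad\text{in $L^1$ as $A\to\infty$,}\qquad\chi:=\frac\beta{2\beta+1}.
\]
Moreover $C_1=4/27$.
\end{prop}

\begin{proof}
By Lemma \ref{L:restart}(b), $R_{t+t'}(w+w')$ stochastically dominates the sum of independent copies of $R_t(w)$ and $R_{t'}(w')$. So $A\mapsto\E[R_A(wA)]$ is superadditive and nonnegative, and $\E[R_A(wA)]/A$ converges to its supremum, which we call $\psi(w)$. This number is finite by Lemma \ref{L:exp}. Comparison with i.i.d.\ sums shows that $\E[(\psi(w)-R_A(wA)/A)^+]\to0$. Together with the convergence of the means, this gives convergence in $L^1$.

Apply Theorem \ref{T:limit} with the scale $s\eps$ and the toll unit $s^{1/\beta}\kappa_\eps$. It shows that $R_t(w)$ has the law of $sR_{t/s^2}(s^{1/\beta}w)$. Hence $R_A(wA)$ has the law of $\sqrt A\,R_1(wA^{1/(2\chi)})$. It follows that $\psi(w)=\psi(1)w^\chi$, and that $R_1(w)/w^\chi\to\psi(1)$ in probability as $w\to\infty$. Proposition \ref{P:one} gives $\E[R_t(1)]>0$ for small $t$, so $\psi(1)>0$. We set $C_\beta=\psi(1)^{-1/\chi}$. For $\beta=1$, Theorem \ref{T:BE} and \eqref{veto} give $\psi(1)=3\cdot2^{-2/3}$, so $C_1=4/27$.
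\end{proof}

\section{Asymptotics of the time constant}\label{S:shape}

In this section we prove Theorem \ref{T:main}. Take $\eps=\delta/\sigma$ and $\kappa=\kappa_\eps=q(\delta/\alpha')=\eps^{1/\beta+o(1)}$. The speed $\alpha+\delta$ then rescales to $1$, and we must show that $m(\alpha+\delta)-1\sim C_\beta\eps^2\kappa$.

\subsection{Upper bound}

Fix $w>C_\beta$, so that $\psi(w)>1$, and choose $A$ with $\E[R_A(wA)]>A$. Let
\[
n=\lceil A/\eps^2\rceil,\qquad k=\lceil\eps^{-8-2/\beta}\rceil,\qquad N=kn .
\]
In this subsection $L=L_{2N}$ and $\G=\G_{2N}$. Put $x_0=0$. Let $x_{i+1}$ be the rightmost point of level $(i+1)n$ reached from $(-\infty,x_i-L]\times\{in\}$ by an upward path of toll at most $wA\kappa$. On $\G$, Lemma \ref{L:restart}(b) gives $r(kwA\kappa,N)\ge x_k$.

The increments $x_{i+1}-x_i$ are i.i.d. For small $\eps$, their mean is at least $(\alpha+\delta)n+c/\eps$ by Theorem \ref{T:limit}, and their variance is at most $C/\eps^2$ by Lemma \ref{L:tails}. Let $z=(x,N)$ be the first lattice point with $x\ge(\alpha+\delta)N$. By Chebyshev's inequality, except with probability $C/k$, there is an upward path $\pi$ from $(-\infty,0]\times\{0\}$ to $[x,\infty)\times\{N\}$ of toll at most $kwA\kappa$.

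On $\G$, there is an infinite open path $\gamma_0$ starting in $[0,L]\times\{0\}$. Let $\gamma_1$ be the rightmost infinite downward path of open edges from $(-\infty,x]\times\{N\}$; on $\G$ it starts within distance $L$ of $z$. By Lemma \ref{L:tails} with time reversed, $\gamma_1(0)\ge L$ except with probability $Ce^{-c\sqrt N}$. When all these events occur, $\min\{\max\{\pi,\gamma_0\},\gamma_1\}$ joins $\gamma_0(0)$ to $\gamma_1(N)$, and its toll is at most that of $\pi$. Its ends can be joined to $o$ and $z$ inside a deterministic set of $CL$ edges.

On the exceptional event we use the Cauchy--Schwarz inequality and $\E[T(o,z)^2]\le CN^2$. Since $m$ is nondecreasing on $[0,\infty)$,
\[
m(\alpha+\delta)\le\frac{\E[T(o,z)]}N\le1+\frac{wA\kappa}n+\frac{CL}N+\frac C{\sqrt k}\le1+(w+o(1))\,\eps^2\kappa .
\]
Now let $w\downarrow C_\beta$.

\subsection{Lower bound}

Fix $w_0\in(0,C_\beta)$ and let $\lambda=\psi'(w_0)$. By concavity,
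\[
v_0:=\sup_{w>0}(\psi(w)-\lambda w)=\psi(w_0)-\lambda w_0\in(0,1-\lambda w_0).
\]
Choose $v\in(v_0,1-\lambda w_0)$. We first bound upward paths of arbitrary length.

\begin{lem}\label{L:chernoff}
There are $\vartheta,C>0$ such that for small $\eps$, all $t\in\eps^2\Z_{\ge0}$ and all $w\ge0$,
\[
\E\big[e^{\vartheta(R^\eps_t(w)-\lambda w-vt)}\big]\le C.
\]
\end{lem}

\begin{proof}
Choose $\zeta>0$ with $\lambda\zeta<v-v_0$. For $K,A\ge1$, let $\vartheta=K/A$ and
\[
\Sigma:=\sum_{j\ge1}\E\big[e^{\vartheta(R^\eps_A(j\zeta A)-\lambda(j-1)\zeta A-vA)}\big].
\]
Apply Lemma \ref{L:exp} with $h$ so large that $C/h\le c_1h^\beta\lambda/2$. By Jensen's inequality, there is $C_h$ such that for small $\eps$,
\begin{equation}\label{ui}
\E\big[e^{\vartheta'R^\eps_t(w)}\big]\le e^{\vartheta'(C_hA+\lambda w/2)}\qquad\text{for }0\le\vartheta'\le c_1h^\beta,\ t\le A,\ w\ge0.
\end{equation}
Fix $K$, and let $A\ge2K/(c_1h^\beta)$. Taking $\vartheta'=\vartheta$ in \eqref{ui} bounds the terms of $\Sigma$ by a geometric series that does not depend on $\eps$ or $A$. Taking $\vartheta'=2\vartheta$ gives uniform integrability of each term. By Theorem \ref{T:limit} and Proposition \ref{P:lln},
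\[
\lim_{A\to\infty}\lim_{\eps\downarrow0}\Sigma=\sum_{j\ge1}e^{K(\psi(j\zeta)-\lambda(j-1)\zeta-v)}.
\]
Each bracket on the right is at most $v_0+\lambda\zeta-v<0$, and the brackets tend to $-\infty$ linearly in $j$. So the sum tends to $0$ as $K\to\infty$. We can thus fix $K$ and $A$ such that $\Sigma\le1$ for all small $\eps$.

Cut the time $t/\eps^2$ into full blocks of $\lceil A/\eps^2\rceil$ steps and one shorter block. Given a path of toll at most $w\kappa$, let $j_i\ge1$ be such that its toll in block $i$ lies in $[(j_i-1)\zeta A\kappa,j_i\zeta A\kappa)$. Then $\sum_i(j_i-1)\zeta A\le w$. For fixed $(j_i)$, restarting each block from a full half-line bounds the endpoint by a sum of independent variables. Now sum over $(j_i)$. Each full block contributes a factor of at most $\Sigma\le1$, and the last block contributes a bounded factor by \eqref{ui}.
\end{proof}

It remains to allow downward steps. They are so rare that a count based on disjoint occurrence, in the manner of \cite{K86}, is enough. Fix a small $\eps$, let $N\to\infty$, and put $\mathcal T=\eps^2N$. Let $z_N$ be the first lattice point of level $N$ weakly to the right of $(\alpha+\delta)N$.

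Suppose that a self-avoiding path from $o$ to $z_N$ has weight at most $N+w_0\kappa\mathcal T$. Each downward step lengthens the path by $2$, so the number of such steps is $D\le w_0\kappa\mathcal T/2$. Removing them leaves $D+1$ disjoint upward pieces. Say that piece $i$ has $t_i$ steps and horizontal displacement $x_i$, and let $w_i$ be its toll divided by $\kappa$ and rounded up to an integer. Then
\[
\sum t_i=N+D,\qquad\sum x_i\ge(\alpha+\delta)N-D,\qquad\sum w_i\le w_0\mathcal T+D+1 .
\]
By Lemma \ref{L:chernoff}, an upward path with a given starting point, displacement $(x_i,t_i)$ and toll at most $w_i\kappa$ exists with probability at most
\[
C\exp\Big(-\vartheta\Big[\frac\eps\sigma(x_i-\alpha t_i)-v\eps^2t_i-\lambda w_i\Big]\Big).
\]
These events are decreasing in the weights and occur disjointly. By the BK inequality, given values of $(x_i,t_i,w_i)_i$ and given directions of the downward steps are realized with probability at most
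\[
\exp\big(-\vartheta(1-v-\lambda w_0)\mathcal T+C(D+1)\big).
\]

Such data are described by $D$ signs and by $3(D+1)$ nonnegative integers with sum at most $3N$, namely the $w_i$ and the numbers of left and right steps in each piece. For large $N$ their number is therefore at most
\[
\Big(\frac{CN}{D+1}\Big)^{3(D+1)}\le\exp\Big(C\kappa\,\mathcal T\log\frac C{\eps^2\kappa}\Big).
\]
Since $\kappa=\eps^{1/\beta+o(1)}$, we have $\kappa\log(C/(\eps^2\kappa))\to0$ as $\eps\downarrow0$. Also $1-v-\lambda w_0>0$. Summing over $D$, we conclude that for every small enough $\eps$,
\[
\P\big(T(o,z_N)\le N+w_0\eps^2\kappa N\big)\to0\qquad\text{as }N\to\infty .
\]
As $T(o,z_N)/N\to m(\alpha+\delta)$, this gives $m(\alpha+\delta)\ge1+w_0\eps^2\kappa$. Letting $w_0\uparrow C_\beta$ completes the proof of Theorem \ref{T:main}. \qed

\end{document}
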